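\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,dsfont,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\1{\mathds{1}}
\def\M{\mathcal{M}}
\def\m{\mathfrak{m}}
\newcommand{\Tile}{\operatorname{Tile}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Translational tilings of the plane by measurable sets]{Periodicity of translational tilings of the plane by bounded measurable sets}
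\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52C22, 52C23, 42A75}

\begin{abstract}
We prove that every translational tiling of $\R^2$ by a bounded measurable set is weakly periodic, that is, a finite disjoint union of sets each of which has a non-zero period. This was known for rational polygonal tiles and, under a further assumption on the tiling, for axis-parallel polygonal tiles. We deduce that a bounded measurable set tiles the plane periodically if and only if it has a tiling of finite local complexity. This contains the periodic tiling conjecture for rational polygonal sets. It also gives the conjecture for every polygonal set, with arbitrary real vertices, that has an edge-to-edge tiling.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be bounded and measurable. A countable set $T\subset\R^d$ is a \emph{tiling} by $\Omega$ if almost every point lies in exactly one of the sets $\Omega+t$, $t\in T$. We write $\Tile(\Omega;\R^d)$ for the collection of these sets $T$, and call $\Omega$ a \emph{tile} if it is non-empty.

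The \emph{periodic tiling conjecture} (PTC) predicts that every tile has a \emph{periodic} tiling, meaning one that is invariant under a full-rank lattice. It is true on the line \cite{LW,KL} and false in high dimensions \cite{GT24}; a counterexample in dimension three is announced in \cite{OAI}. In the plane it holds for topological disks \cite{GBN,Ken}. The analogous statement in $\Z^2$ was proved by Bhattacharya \cite{Bh}, and Greenfeld and Tao \cite{GT} then showed that \emph{all} tilings of $\Z^2$ by a finite set are weakly periodic in the following sense.

\begin{definition}[Weak periodicity, finite local complexity]
A set $S\subset\R^2$ is \emph{$h$-periodic} if $S+h=S$. It is \emph{weakly periodic} if it is a finite disjoint union of sets, each $h$-periodic for some $h\neq0$. It has \emph{finite local complexity} if $S-S$ has finitely many points in every ball.
\end{definition}

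De Dios Pont, Greb\'ik, Greenfeld and Madrid \cite{rat} carried both discrete theorems over to \emph{polygonal sets} (bounded open sets, possibly disconnected, bounded by finitely many segments) with rational vertices: such a tile has a periodic tiling, and all its tilings are weakly periodic. In \cite{axis} the same authors allow arbitrary vertices but require edges parallel to the axes. For these tiles they prove that a tiling is weakly periodic if it is topologically minimal or has finite local complexity, and that in the second case a periodic tiling exists. They remark that their method extends to edges of rational slope, and leave open the cases of general polygonal sets and of measurable sets. Both papers work by reduction to $\Z^2$.

\subsection{Measurable tiles}
Our main result needs no assumption on the tile or on the tiling.

\begin{theorem}[Every planar tiling is weakly periodic]\label{thm:weak}
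Let $\Omega\subset\R^2$ be a bounded measurable tile. There are non-zero vectors $h_1,\dots,h_m$, depending only on $\Omega$, with the following property. For every $T\in\Tile(\Omega;\R^2)$ there are an integer $N\ge1$ and a partition $T=T_1\sqcup\dots\sqcup T_m$ in which $T_j$ is $Nh_j$-periodic.
\end{theorem}

Examples in \cite{GT}, thickened by a unit square, show that $T$ itself need not have a period, and that weak periodicity can fail for multiple tilings.

Theorem~\ref{thm:weak} yields a characterization of the planar tiles that satisfy PTC.

\begin{theorem}[PTC and finite local complexity]\label{thm:ptc}
A bounded measurable set $\Omega\subset\R^2$ has a periodic tiling if and only if it has a tiling of finite local complexity.
\end{theorem}

A rational polygonal tile has a tiling contained in a lattice, by the elementary sliding argument of \cite[Section~2]{rat}. Thus Theorems~\ref{thm:weak} and~\ref{thm:ptc} contain both theorems of \cite{rat}. We also obtain PTC for classes of polygonal sets with no arithmetic condition on vertices or slopes.

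\begin{corollary}\label{cor:poly}
Let $\Omega$ be a polygonal set, equal to the interior of its closure. Suppose that it has a tiling which is edge-to-edge, or one in which the segments contained in the union of the tile boundaries have bounded length. Then $\Omega$ has a periodic tiling.
\end{corollary}

We do not prove PTC for all planar tiles, since the vectors $h_j$ need not lie in one lattice and the pieces $T_j$ may slide. We also do not bound $N$ in terms of $\Omega$, and we do not address the results of \cite{axis} on quasi-periodic tilings and decidability.

\subsection{Outline of our arguments}
We work directly in $\R^2$, without discretizing the tile.
\begin{itemize}
\item[(1)] In Section~\ref{sec:sum} we write $\1_T$ as a finite sum of real functions $\varphi_j$, each with a period. The zeros of $\widehat{\1_\Omega}$ leave many gaps, and this forces certain integer determinants to vanish. The principle is that of the theorems of P\'olya--Carlson and Szeg\H{o} (see \cite{BSW} for the latter). The use of the Bohr compactification for tilings goes back to an argument of Meyer; see \cite{KL}. We finish with the dilation argument of Kari and Szabados \cite{KS}; see \cite{HK} for related work on Delone sets.
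\item[(2)] In Section~\ref{sec:ap} we show that the part of $\varphi_j$ that survives convolution with $\1_\Omega$ is almost periodic. This takes the place of the slicing lemma of \cite{GT}.
\item[(3)] In Section~\ref{sec:coset} we prove the theorem up to a set of density zero. As in \cite{GT}, we combine a positivity property with Weyl's theorem. In \cite{GT} positivity comes from dilating the finite tile. That is not available here, and the substitute, Lemma~\ref{lem:key}, is the main new step.
\item[(4)] In Section~\ref{sec:structure} we remove the exceptional set and obtain Theorem~\ref{thm:weak}. Section~\ref{sec:periodic} deduces Theorem~\ref{thm:ptc} and Corollary~\ref{cor:poly}.
\end{itemize}

\subsection{Notation}
Fix a tile $\Omega$, which we may take to be Borel, and put $f=\1_\Omega$. Since $|\Omega|>0$, there is $\delta>0$ such that every tiling is $\delta$-separated. We write $e(t)=e^{2\pi it}$, $\tau_h\varphi=\varphi(\cdot+h)$ and $\Delta_h=\tau_h-1$. Two vectors, or two lattices, are \emph{commensurable} if they have the same $\Q$-span. Note that incommensurable vectors may be parallel.

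Let $\M$ be the space of functions $\varphi\colon\R^2\to\R$ with $\sup_x\sum_{y\in B(x,1)}|\varphi(y)|<\infty$. We identify $\varphi\in\M$ with the translation-bounded measure having mass $\varphi(y)$ at $y$. The tiling condition then reads $f*\1_T=1$ a.e. Limits of measures are vague limits. We call $\varphi\in\M$ \emph{sparse} if
\[
\sup_x\sum_{y\in B(x,R)}|\varphi(y)|=o(R^2)\qquad(R\to\infty),
\]
and we call a set sparse if its indicator is.

A \emph{Bohr neighborhood} in $\R$, $\R^2$, $\Z$ or a lattice is a set containing all points at which finitely many given continuous characters are within a given $\epsilon>0$ of $1$. Such sets are relatively dense. In particular, each translate of a Bohr neighborhood in $\R^2$ contains points arbitrarily far from any given sparse set. A bounded continuous function $g$ is \emph{almost periodic} if $\{x:\|\tau_xg-g\|_\infty<\epsilon\}$ is a Bohr neighborhood for every $\epsilon>0$. A translation-bounded measure $\mu$ is almost periodic if $\chi*\mu$ is for every $\chi\in C_c$. We use the Bohl--Bohr theorem: a bounded primitive of an almost periodic function on $\R$ is almost periodic \cite{LZ}.

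\section{From a tiling to a sum of periodic functions}\label{sec:sum}

This section proves the following statement.

\begin{proposition}[A difference equation]\label{prop:diff}
There are pairwise incommensurable non-zero vectors $h_1,\dots,h_m$ such that $\Delta_{h_1}\cdots\Delta_{h_m}\1_T=0$ for every $T\in\Tile(\Omega;\R^2)$.
\end{proposition}

\subsection{Averaging}
Let $h_1,\dots,h_m$ be non-zero vectors. Fix an invariant mean on $\Z$, and let $A_j\varphi(x)$ be the mean of $n\mapsto\varphi(x+nh_j)$. Then $A_j$ projects $\M$ onto its $h_j$-periodic elements and commutes with translations. It does not increase $\sup_x\sum_{B(x,R)}|\varphi|$.

A coset $C$ of a lattice $\Lambda_C$ is \emph{adapted} if $h_j\in\Lambda_C$ whenever $h_j\in\Q\Lambda_C$. We then put $J_C=\{j:h_j\in\Lambda_C\}$.

\begin{lemma}[Periodic decomposition]\label{lem:dec}
Let $\varphi\in\M$.
\begin{itemize}
\item[(i)] If $\Delta_{h_1}\cdots\Delta_{h_m}\varphi=0$, then $\varphi=\sum_j\varphi_j$ with $h_j$-periodic $\varphi_j\in\M$. If $\varphi$ is sparse, so are the $\varphi_j$. If $\varphi$ is supported on finitely many adapted cosets $C$, then $\varphi_j$ is supported on those with $j\in J_C$.
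\item[(ii)] Suppose that the $h_j$ are pairwise incommensurable, that $\varphi=\sum_j\varphi_j$ with $h_j$-periodic $\varphi_j\in\M$, and that $\varphi$ takes values in $I\subset\R$. Then
\[
\dist(\varphi_j(x),I)\le\sum_{i\ne j}A_j|\varphi_i|(x).
\]
Each $A_j|\varphi_i|$ is $\langle h_i,h_j\rangle$-invariant, and it vanishes if $h_i$ is parallel to $h_j$ or $\varphi_i$ is sparse.
\item[(iii)] If $\varphi$ is $h_j$-periodic, $C$ is adapted and $j\notin J_C$, then $\varphi\1_C$ is sparse.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $\Delta_{h_2}\cdots\Delta_{h_m}\varphi$ is $h_1$-periodic, so $\Delta_{h_2}\cdots\Delta_{h_m}(1-A_1)\varphi=0$. By induction $\prod_j(1-A_j)\varphi=0$. Take $\varphi_j=A_j\prod_{i<j}(1-A_i)\varphi$. For the claim on supports, note that a progression $x+\Z h_j$ meets $C$ at most once if $j\notin J_C$.

(ii) Average the identity $\varphi_j(x)=\varphi(x+nh_j)-\sum_{i\neq j}\varphi_i(x+nh_j)$, after taking the distance to $I$. A non-zero element of $\M$ cannot be invariant under a non-discrete group, and a non-zero sparse one cannot be invariant under a lattice.

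(iii) Each progression $x+\Z h_j$ meets $C$ at most once. Those that meet a given ball of radius $R$ all have a point in one rectangle of size $|h_j|\times2R$. So the sum of $|\varphi|\1_C$ over the ball is $O(R)$.
\end{proof}

\subsection{Spectral gaps}

\begin{lemma}[Many gaps]\label{lem:gaps}
There is $\rho>0$ such that the set $X$ of $\xi\in\R^2$ at distance more than $2\rho$ from $\{0\}\cup\{\zeta\in\R^2:\widehat f(\zeta)=0\}$ occupies at least half of $[-L,L]^2$ for all large $L$.
\end{lemma}

\begin{proof}
Put $u=\log(|\widehat f|/|\Omega|)$ on $\C^2$. For some $\sigma>0$ we have $u(z)\le\sigma(|\Im z_1|+|\Im z_2|)$ and, as $f\ge0$, also $u(0,it)\ge-\sigma|t|$ for real $t$. Implied constants below depend only on $\sigma$.

Let $L\ge1$ and $|y|\le1$. The function $z\mapsto|\Omega|^{-1}e^{i\sigma z-\sigma}\widehat f(0,z+iy)$ is bounded by $1$ in the upper half-plane, and has modulus at least $e^{-4\sigma L}$ at $iL$. The Poisson kernel at $iL$ is $\gg1/L$ on $[-2L,2L]$, so the Poisson inequality gives
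\[
\int_{-2L}^{2L}|u(0,x+iy)|\,dx\ll L^2 .
\]
By Jensen's formula, $\widehat f(\cdot,x+iy)$ has $\ll L+|u(0,x+iy)|$ zeros in the disk of radius $3L$. Let $0<r\le1/2$. Integrating in $x$ and $y$, we see that the Laplacian of $u$ in the variable $z_1$ gives mass $\ll rL^2$ to
\[
\{z\in\C^2:|\Re z_1|,|\Re z_2|\le2L,\ |\Im z_1|,|\Im z_2|\le r\}.
\]
The same holds in the variable $z_2$, and hence for the full Laplacian.

By Lelong's inequality \cite{LG}, the Laplacian of $u$ gives mass $\gg r^2$ to every ball of radius $r$ in $\C^2$ centered at a zero of $\widehat f$. So a $2r$-separated set of real zeros in $[-3L/2,3L/2]^2$ has $\ll L^2/r$ points. Thus the $r$-neighborhood of the real zeros meets $[-L,L]^2$ in area $\ll rL^2$. Take $r$ small and $\rho=r/3$.
\end{proof}

\begin{lemma}[A finite linear relation]\label{lem:ann}
There is a non-zero finitely supported $p\colon\R^2\to\Z$ such that $\sum_yp(y)\1_T(y)=0$ for every $T\in\Tile(\Omega;\R^2)$.
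\end{lemma}

\begin{proof}
Let $\mathbf B$ be the compact dual of the discrete group $\R^2$, with its Haar probability measure. For $w\in\ell^2(\R^2)$ put $\widehat w(\gamma)=\sum_yw(y)\gamma(y)\in L^2(\mathbf B)$. Write $e_\xi(y)=e(\xi\cdot y)$. Let $K$ and $K'$ be the closures in $\mathbf B$ of $\{e_\xi:\xi\in X\}$ and $\{e_\xi:\xi\in X+B(0,\rho)\}$. The $e_\xi$ with $\xi\in[-L,L]^2$ equidistribute as $L\to\infty$ and $K$ is closed, so $K$ has measure at least $1/2$.

Let $\widehat k=\1_K$, let $\psi$ be a smooth probability density supported in $B(0,\rho)$, and put $g(y)=k(y)\int\psi(\eta)e(-\eta\cdot y)\,d\eta$. Then $\widehat g$ is an average of the indicators of the sets $Ke_\eta$, $|\eta|<\rho$. Hence
\[
0\le\widehat g\le\1_{K'},\qquad\|g\|_2\ge1/2 .
\]

Let $R$ be large. Call a quantity \emph{negligible} if it is $O_a(R^{-a})$ for every $a$, uniformly in $T$. Since $\psi$ is smooth, there is a finite $S\subset B(0,R)$ such that $g_S=g\1_S$ has $\|g-g_S\|_2$ negligible.

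Fix $\chi\in C_c^\infty(\R^2)$ equal to $1$ on $B(0,3)$, and put $w_T=\chi(\cdot/R)\1_T$. Since $f*\1_T=1$, the distributional Fourier transform of the measure $\1_T$ is supported in the symmetric set $\{0\}\cup\{\widehat f=0\}$. Now $\chi(\cdot/R)$ is the sum of a Schwartz function with spectrum in $B(0,\rho/2)$ and one whose Schwartz seminorms are negligible. It follows that $\widehat{w_T}(e_\xi)$ is negligible uniformly for $\xi\in X+B(0,\rho)$. By continuity $\widehat{w_T}$ is negligible on $K'$. As $\|w_T\|_1\ll R^2$,
\begin{equation}\label{eq:negl}
\|\widehat{g_S}\,\widehat{w_T}\|_2\le\|\widehat g\,\widehat{w_T}\|_2+\|g-g_S\|_2\|w_T\|_1\quad\text{is negligible.}
\end{equation}

Choose a finite non-empty $E_0\subset\R^2$ with $|E_0+S|\le2|E_0|$, and cut it by a grid of squares of side $R$. Each point of $E_0+S$ arises from at most nine parts. So, after a translation, some non-empty part $E\subset[0,R)^2$ satisfies $|E+S|\le18|E|$. Put $E'=E+S\subset B(0,3R)$.

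Convolution with $g$ is an operator $\ell^2(E)\to\ell^2(\R^2)$ of norm at most $1$ and squared Hilbert--Schmidt norm at least $|E|/4$. So at least $3|E|/16$ of its singular values are $\ge1/4$. It differs from convolution with $g_S$, an operator $G\colon\ell^2(E)\to\ell^2(E')$, by an operator of squared Hilbert--Schmidt norm $o(|E|)$. By Weyl's inequality, at least $|E|/8$ singular values of $G$ are $\ge1/8$. The corresponding singular vectors span a subspace $V\subset\ell^2(E')$ with $\dim V\ge|E'|/144$.

Let $v_T$ be the restriction of $\1_T$ to $E'$; it is also the restriction of $w_T$. We have $\|v_T\|_2\ll R$. The projection of $v_T$ to $V$ has norm at most $8\|G^*v_T\|_2$, which is negligible by \eqref{eq:negl}. So the linear map that multiplies $V$ by $R^{200}$ and fixes $V^\perp$ sends each $v_T$ to a vector of norm $O(R)$. By Hadamard's inequality, any $|E'|$ of the vectors $v_T$ have determinant of modulus at most
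\[
\bigl(O(R)\,R^{-200/144}\bigr)^{|E'|}<1 .
\]
The determinant is an integer, so it vanishes. Thus the $v_T$ span a proper subspace of $\Q^{E'}$, and we take $p$ orthogonal to it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
We follow \cite{KS}. Let $a_0,\dots,a_k$ be the points of the support of $p$, put $s=\sum_i|p(a_i)|$, and let $P_r=\sum_ip(a_i)\tau_{ra_i}$. Translates of tilings are tilings, so $P_1\1_T=0$. Suppose $P_r\1_T=0$ and $q>s$ is prime. Then $P_{qr}\equiv P_r^q\pmod q$ and $|P_{qr}\1_T|\le s$, so $P_{qr}\1_T=0$. Hence $P_{1+nQ}\1_T=0$ for all $n\ge0$, where $Q=s!$. Expanding $\prod_{i\ge1}(Y-\tau_{Qa_i})=\sum_nb_nY^n$, we get
\[
0=\sum_nb_nP_{1+nQ}\1_T=p(a_0)\,\tau_{a_0}\prod_{i\ge1}(\tau_{Qa_0}-\tau_{Qa_i})\1_T .
\]
By Lemma~\ref{lem:dec}(i), $\1_T$ is a sum of functions with periods $Q(a_0-a_i)$. Replace each class of commensurable periods by one common multiple.
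\end{proof}

\section{Almost periodicity of the summands}\label{sec:ap}

Fix a tiling $T$. A \emph{decomposition of $T$} is an identity $\1_T=\sum_j\varphi_j$, where $\varphi_j\in\M$ is $h_j$-periodic and the $h_j$ are pairwise incommensurable. Section~\ref{sec:sum} provides one.

Given $h\ne0$, take orthonormal coordinates $(x,y)$ in which $h=(0,p)$; we may assume $p>0$. For an $h$-periodic translation-bounded measure $\mu$ and $\eta\in p^{-1}\Z$, define a measure and a function on $\R$ by
\[
\mu^\eta(B)=\frac1p\int_{B\times[0,p)}e(-\eta y)\,d\mu,\qquad f^\eta(x)=\int f(x,y)e(-\eta y)\,dy .
\]
The map $\mu\mapsto\mu^\eta$ respects vague limits, and the Fourier coefficients of $f*\mu$ in the variable $y$ are $f^\eta*\mu^\eta$. In particular, for the restriction of $\mu$ to a line $\ell=\{x=x_0\}$,
\begin{equation}\label{eq:line}
(f*\mu|_\ell)^\eta=\mu^\eta(\{x_0\})\,f^\eta(\cdot-x_0).
\end{equation}
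Call $\eta\in p^{-1}\Z$ \emph{active} for $h$ if $f^\eta$ is not zero a.e. The frequency $0$ is always active.

\begin{lemma}[Active frequencies]\label{lem:ap}
In any decomposition of $T$, the measure $\varphi_j^\eta$ is almost periodic whenever $\eta$ is active for $h_j$.
\end{lemma}

\begin{proof}
Let $I$ be the set of $i$ with $h_i$ parallel to $h_j$, and write $h_i=\pm(0,p_i)$ for $i\in I$. Put $D=\Delta_{(1,0)}\prod_{i\notin I}\Delta_{h_i}$ and $\nu_i=D\varphi_i$. Then $\sum_{i\in I}\nu_i=D\1_T$ is integer-valued, so each $\nu_i$ is integer-valued by Lemma~\ref{lem:dec}(ii). Also $f*\sum_{i\in I}\nu_i=0$. Two of the groups $p_i^{-1}\Z$ meet only in $0$, so taking mean values in $y$ gives
\[
f^\eta*\nu_i^\eta=0\quad(0\ne\eta\in p_i^{-1}\Z),\qquad f^0*\sum_{i\in I}\nu_i^0=0 .
\]
A translation-bounded measure on $\R$ that is annihilated by a non-zero compactly supported function has locally finite spectrum. It is therefore almost periodic, since its convolutions with band-limited Schwartz functions are trigonometric polynomials. This applies to $\sum_i\nu_i^0$, and to $\nu_i^\eta$ for active $\eta\neq0$.

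Suppose that $\nu_j^0$ is not almost periodic. Then there are nets $t,t'$ in $\R$, with $t-t'$ eventually in every Bohr neighborhood, such that the limits
\[
\sigma_i=\lim(\tau_{(t,0)}\nu_i-\tau_{(t',0)}\nu_i),\qquad i\in I,
\]
exist and $\sigma_j^0\ne0$. Each $\sigma_i$ is an integer-valued element of $\M$. We have $\sigma_i^\eta=0$ for active $\eta\ne0$, and $\sum_i\sigma_i^0=0$. So for some $x_0$ there are two indices $i$ with $\sigma_i^0(\{x_0\})=n_i/p_i$ and $n_i\in\Z\setminus\{0\}$. By \eqref{eq:line}, for both of them the function $(n_i/p_i)f^0(x-x_0)$ equals $f*\sigma_i|_\ell$ a.e., and so is integer-valued. This makes two of the $p_i$ commensurable, a contradiction.

Thus $(D\varphi_j)^\eta$ is almost periodic for all active $\eta$. We remove the factors $\Delta_{(a,b)}$ of $D$ one at a time. They have $a\ne0$, and $(\tau_{(a,b)}\mu)^\eta=e(\eta b)\tau_a\mu^\eta$. So it suffices to show that a bounded uniformly continuous $g$ on $\R$ is almost periodic if $\lambda\tau_ag-g$ is, where $|\lambda|=1$.

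If $e(\theta a)=\lambda$, the bounded function $\int_x^{x+a}e(\theta s)g(s)\,ds$ has an almost periodic derivative. By the Bohl--Bohr theorem, $\int_0^ae(\theta s)g(x+s)\,ds$ is almost periodic in $x$. These exponentials span a dense subspace of $L^1$ of the interval between $0$ and $a$. Hence $g$ is a uniform limit of almost periodic functions.
\end{proof}

\begin{corollary}\label{cor:q}
For any decomposition of $T$, the functions
\[
q_j(z)=\frac1{|\Omega|}\sum_t\varphi_j(t)\,|(\Omega+t)\cap(\Omega+z)|
\]
are almost periodic on $\R^2$, and $\sum_jq_j=1$.
\end{corollary}

\begin{proof}
The function $q_j=|\Omega|^{-1}f(-\cdot)*f*\varphi_j$ is bounded, uniformly continuous and $h_j$-periodic. Its coefficient $q_j^\eta$ is almost periodic if $\eta$ is active, and zero otherwise. Apply Fej\'er's theorem. The last identity follows from $f*\1_T=1$.
\end{proof}

\section{Weak periodicity up to a sparse set}\label{sec:coset}

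Let $h_1,\dots,h_m$ be as in Proposition~\ref{prop:diff}. Our aim here is an approximate form of Theorem~\ref{thm:weak}.

\begin{proposition}[Approximate weak periodicity]\label{prop:approx}
There are finitely many sets $S$ with $\1_S\in\M$, each invariant under a positive integer multiple of some $h_j$, such that $\1_T-\sum_S\1_S$ is sparse.
\end{proposition}

\subsection{Reduction to lattice cosets}
We first show that the summands interact only on finitely many lattice cosets. For non-parallel $h_i,h_j$, let $\Lambda_{ij}$ be the lattice generated by all $h_k\in\Q h_i+\Q h_j$. Its cosets are adapted, and two such lattices are either equal or incommensurable.

\begin{lemma}[Splitting]\label{lem:split}
There are $h_j$-periodic sets $S_j$ with $\1_{S_j}\in\M$, a finite family $\mathcal C$ of cosets of the lattices $\Lambda_{ij}$, and $h_j$-periodic functions $\varphi_{C,j}\in\M$ supported on $C$, for $C\in\mathcal C$ and $j\in J_C$, such that
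\begin{equation}\label{eq:split}
\1_T=\sum_j\1_{S_j}+\sum_{C\in\mathcal C}F_C,\qquad F_C=\sum_{j\in J_C}\varphi_{C,j}.
\end{equation}
Each $F_C$ is integer-valued outside finitely many lines, and equals $\1_{T\cap C}$ outside a sparse set.
\end{lemma}

\begin{proof}
Take a decomposition $\1_T=\sum\varphi_j$ and put $\epsilon=1/(3m^2)$. For non-parallel $h_i,h_j$, the set $\{A_j|\varphi_i|\ge\epsilon\}$ is locally finite and $\langle h_i,h_j\rangle$-invariant. Cover it by finitely many cosets of $\Lambda_{ij}$, and let $\mathcal C$ consist of all cosets so obtained. Let $Y_j$ be the union of the $C\in\mathcal C$ with $j\in J_C$.

By Lemma~\ref{lem:dec}(ii), $\varphi_j$ is within $m\epsilon$ of $\{0,1\}$ outside $Y_j$. Put
\[
S_j=\{x\notin Y_j:\varphi_j(x)>1/2\},\qquad F=\1_T-\sum_j\1_{S_j}.
\]
The function $F$ is integer-valued, and $|F|\le m^2\epsilon<1$ outside $\bigcup\mathcal C$. So it vanishes there. By Lemma~\ref{lem:dec}(i), $F=\sum\varphi_j'$ with $\varphi_j'$ $h_j$-periodic and supported on $Y_j$. Order $\mathcal C$. Let $\varphi_{C,j}$ be the restriction of $\varphi_j'$ to the points of $C$ that lie in no earlier $C'$ with $j\in J_{C'}$. This gives \eqref{eq:split}.

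We have $F_C=F$ at the points of $C$ that lie in no other member of $\mathcal C$, and two members meet in a subset of a line. Finally, $S_j\cap C$ is empty if $j\in J_C$, and is sparse otherwise by Lemma~\ref{lem:dec}(iii).
\end{proof}

We denote all the summands in \eqref{eq:split} by $F_\alpha=\sum_{j\in J_\alpha}\varphi_{\alpha,j}$, where $J_\alpha=\{j\}$ for the summand $\1_{S_j}$. For the rest of this section we use the decomposition of $T$ given by $\varphi_j=\sum_{\alpha:\,j\in J_\alpha}\varphi_{\alpha,j}$. Fix a sparse set $Z$ outside which every $F_\alpha$ takes values in $\{0,1\}$.

Fix $C\in\mathcal C$ and put $J=J_C$. After a translation, $C$ is a lattice $\Lambda$. Let $b\Lambda$ be its Bohr compactification. Every non-empty open subset of $b\Lambda$ meets $\Lambda$ in a relatively dense, hence non-sparse, set.

\begin{definition}[Essential oscillation]
Let $u\colon\Lambda\to\R$ be bounded and $\omega\in b\Lambda$. Let $u^+(\omega)$ be the infimum of the $c$ for which $\{x\in V\cap\Lambda:u(x)>c\}$ is sparse for some neighborhood $V$ of $\omega$. Put $u^-=-(-u)^+$ and $\osc u=u^+-u^-\ge0$.
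\end{definition}

The functions $u^+$, $-u^-$ and $\osc u$ are upper semicontinuous.

\subsection{Positivity}
We shall average a periodic function along several lines transversal to its period, and we need all these averages to agree. The next lemma arranges this, even when the slopes are irrational.

\begin{lemma}[An almost affine-invariant mean]\label{lem:mean}
Let $\epsilon>0$, let $A\subset\R\setminus\{0\}$ be finite, and let $U\subset\R$ be a Bohr neighborhood. There are a mean $\m$ on $\ell^\infty(\R)$ and a Bohr neighborhood $U'$ such that $\m(\1_U)=1$ and
\[
|\m_s\,g(cs+t)-\m_s\,g(s)|\le\epsilon\|g\|_\infty\qquad(c\in A,\ t\in U',\ g\in\ell^\infty(\R)).
\]
\end{lemma}

\begin{proof}
Choose a finite non-empty $D\subset\R\setminus\{0\}$ with $|cD\,\triangle\,D|\le\epsilon|D|/2$ for $c\in A$. Let $\mathbf M$ be a translation-invariant mean on $\ell^\infty(\R)$. Choose an almost periodic $\beta\ge0$ that vanishes outside $\bigcap_{d\in D}d^{-1}U$ and has $\mathbf M\beta=1$. Put
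\[
\m(g)=\frac1{|D|}\sum_{d\in D}\mathbf M_s\bigl(\beta(s)g(ds)\bigr).
\]
Let $U'$ be the set of $t$ with $\|\tau_{-t/d}\beta-\beta\|_\infty\le\epsilon/2$ for all $d\in D$. Removing $c$ and then $t$ from $\m_s\,g(cs+t)$ changes it by at most $\epsilon\|g\|_\infty/2$ each time.
\end{proof}

\begin{lemma}[Positivity]\label{lem:key}
For every $\omega\in b\Lambda$ we have $\sum_{j\in J}\varphi_{C,j}^+(\omega)\le1$.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of base points.} Fix a vector $h_0$ parallel to none of $h_1,\dots,h_m$. Let $A$ consist of the ratios $\det(h_k,h_i)/\det(h_l,h_i)$, $0\le i,k,l\le m$, in which both determinants are non-zero. Consider the pairs $(n,U)$, with $n\ge 1$ an integer and $U\subset\R$ a Bohr neighborhood, directed by increasing $n$ and decreasing $U$. All limits below are along this net or a subnet.

For each pair, take $\m$ and $U'$ from Lemma~\ref{lem:mean} with $\epsilon=1/n$. Then choose points $x_j\in\Lambda$, $j\in J$, such that:
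\begin{itemize}
\item[(a)] $|\varphi_{C,j}(x_j)-\varphi_{C,j}^+(\omega)|\le1/n$;
\item[(b)] $x_{j'}-x_j\in U'h_l+Uh_i$ for all $j,j'\in J$ and all non-parallel $h_l,h_i$;
\item[(c)] the set $\{s:\dist(x_j+sh_l,Z)\le n\}$ has $\m$-mean at most $1/n$ for $l\in\{0,j\}$.
\end{itemize}
This is possible. Condition (b) holds once all $x_j$ lie in a small enough neighborhood $V$ of $\omega$. The points of $V\cap\Lambda$ satisfying (a) form a non-sparse set. Finally, a ball of radius $R$ contains $o(R^2)$ points $x\in\Lambda$ with $\dist(x+sh_l,Z)\le n$, uniformly in $s$ and in the center. Applying $\m$ and Markov's inequality shows that the points violating (c) form a sparse set.

\emph{Step 2: limit measures.} Let $G$ be a bounded, uniformly continuous, $h_i$-periodic function on $\R^2$. Let $j,j'\in J$, and let $h_k,h_l$ not be parallel to $h_i$. We claim that
\begin{equation}\label{eq:consistent}
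\begin{aligned}
\m_sG(x_j+sh_i)-G(x_j)&\to0,\\
\m_sG(x_{j'}+sh_k)-\m_sG(x_j+sh_l)&\to0 .
\end{aligned}
\end{equation}
For each fixed real $c'$, the numbers $c's$ with $s\in U$ are uniformly within $o(1)$ of $\Z$. This gives the first limit. For the second, write $h_k=ch_l+c'h_i$, so that $c\in A$. By (b),
\[
x_{j'}+sh_k=x_j+(cs+t)h_l+(c's+t')h_i\quad\text{with }t\in U',\ t'\in U.
\]
For $s\in U$ the last term changes $G$ by $o(1)$. Now apply Lemma~\ref{lem:mean}.

Means of measures are defined by testing against $C_c(\R^2)$. Passing to a subnet, we may assume that the limits
\[
\Phi_{\alpha,j}=\lim\tau_{x_j}\varphi_{\alpha,j}\quad(j\in J\cap J_\alpha),\qquad
\Psi_{\alpha,i}=\lim\m_s\tau_{x_j+sh_l}\varphi_{\alpha,i}\quad(i\in J_\alpha)
\]
exist. In the second limit $j\in J$ and $h_l$ is not parallel to $h_i$; by \eqref{eq:consistent} it does not depend on $j$ or $l$. Put
\[
a_\alpha=\sum_{i\in J_\alpha}\Psi_{\alpha,i},\qquad a=\sum_\alpha a_\alpha,\qquad u_{\alpha,j}=\Phi_{\alpha,j}-\Psi_{\alpha,j}.
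\]
The vectors $h_i$, $i\in J_\alpha$, are pairwise non-parallel. So \eqref{eq:consistent} and (c) give
\begin{equation}\label{eq:pos}
a_\alpha=\lim\m_s\tau_{x_j+sh_0}F_\alpha\ge0,\qquad a_\alpha+u_{\alpha,j}=\lim\m_s\tau_{x_j+sh_j}F_\alpha\ge0,
\end{equation}
the latter for $j\in J\cap J_\alpha$. As $\sum F_\alpha=\1_T$, we also have $f*a=1$ a.e.

For $j\in J$ put $\ell_j=\R h_j$ and
\[
u_j=\sum_{\alpha:\,j\in J_\alpha}u_{\alpha,j}=\lim\m_s(\tau_{x_j}\varphi_j-\tau_{x_j+sh_0}\varphi_j).
\]
If $\eta$ is active for $h_j$ and $\chi\in C_c(\R)$, then $z\mapsto\int\chi\,d(\tau_z\varphi_j)^\eta$ is almost periodic on $\R^2$ by Lemma~\ref{lem:ap}. The set $Uh_0$ eventually lies in any given Bohr neighborhood, so $u_j^\eta=0$. By \eqref{eq:line}, $f*u_j|_{\ell_j}=0$ a.e.

\emph{Step 3: the inequality.} Choose $x\in\Omega$ at which $f*a=1$ and all $f*u_j|_{\ell_j}$ vanish. The set $W=x-\Omega$ contains $0$ and satisfies
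\[
a(W)=1,\qquad u_j(W\cap\ell_j)=0\quad(j\in J).
\]
Solve the last equation for $u_{C,j}(\{0\})$, and use $-u_{\alpha,j}\le a_\alpha$ from \eqref{eq:pos}. This gives
\begin{equation}\label{eq:budget}
u_{C,j}(\{0\})\le a(W\cap\ell_j\setminus\{0\})+\sum_{\alpha\ne C,\ j\in J_\alpha}a_\alpha(\{0\}).
\end{equation}
We sum this over $j\in J$. The sets $\ell_j\setminus\{0\}$ are disjoint. If $\alpha\ne C$ occurs for two values of $j$, then $\alpha$ is a coset of $\Lambda$ other than $\Lambda$. In that case $a_\alpha$ is supported on this coset, because $Uh_0$ lies within $o(1)$ of $\Lambda$, and so $a_\alpha(\{0\})=0$. Therefore no mass is counted twice, and
\[
\sum_{j\in J}\Phi_{C,j}(\{0\})=a_C(\{0\})+\sum_{j\in J}u_{C,j}(\{0\})\le a(W)=1 .
\]
The measures $\tau_{x_j}\varphi_{C,j}$ are supported on $\Lambda$, so $\Phi_{C,j}(\{0\})=\varphi_{C,j}^+(\omega)$ by (a).
\end{proof}

\subsection{Only one summand oscillates}
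Fix $N\ge1$ with $N\Lambda\subset\langle h_i,h_j\rangle$ for all distinct $i,j\in J$. The closures of the cosets of $N\Lambda$ are open and partition $b\Lambda$.

\begin{lemma}[Oscillations are large]\label{lem:osc}
For $j\in J$ and $\omega\in b\Lambda$, the number $\osc\varphi_{C,j}(\omega)$ is either $0$ or at least $1$.
\end{lemma}

\begin{proof}
Let $\omega$ lie in the closure of $c+N\Lambda$. Choose a basis $a,b$ of $N\Lambda$ with $a\in\Z h_j$, and write $\varphi_{C,j}(c+ka+nb)=Q(n)$. For $i\in J\setminus\{j\}$ we have $b\in n_ih_i+\Z h_j$ for some $n_i\in\Z$. So for all integers $t_i$ and $k$,
\[
\Bigl(\prod_{i\in J\setminus\{j\}}\Delta_{t_i}\Bigr)Q(n)=\Bigl(\prod_{i\in J\setminus\{j\}}\Delta_{t_in_ih_i}\Bigr)F_C(c+ka+nb).
\]
Take $k$ large and use Lemma~\ref{lem:split}. We find that the left side is an integer whenever all the arguments of $Q$ occurring in it avoid a fixed finite set. With all $t_i=1$, this shows that $Q$ agrees modulo $1$ with a real polynomial $Q_0$ of degree less than $|J|-1$ for large positive $n$. With $n$ large and negative and all $t_i$ much larger than $|n|$, it shows that $Q(n)\equiv Q_0(n)$ there too. Thus $\varphi_{C,j}\equiv Q_0(n)\pmod1$ on $c+N\Lambda$ outside a sparse set.

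Suppose all coefficients of $Q_0$ of degree at least two are rational. Then $e(Q_0(n))$ extends continuously to the closure of $c+N\Lambda$. Both numbers $e(\varphi_{C,j}^\pm(\omega))$ equal its value at $\omega$, so the oscillation is an integer.

Otherwise, by Weyl's theorem, $e(rQ_0(n))$ has mean zero against every character of $(k,n)\in\Z^2$, for each integer $r\ne0$. Hence in every neighborhood of $\omega$, the values $Q_0(n)$ fall in any given arc of $\R/\Z$ on a set of positive density. So the interval $[\varphi_{C,j}^-(\omega),\varphi_{C,j}^+(\omega)]$ maps onto $\R/\Z$.
\end{proof}

\begin{lemma}[One direction per coset]\label{lem:one}
On the closure of each coset of $N\Lambda$, at most one of the functions $\osc\varphi_{C,j}$, $j\in J$, is not identically zero.
\end{lemma}

\begin{proof}
Suppose this fails for $i\ne j$. Let $H_i$ be the closure of $\Z h_i$ in $b\Lambda$. The set $\{\osc\varphi_{C,i}\ge1\}$ is closed and $h_i$-invariant, hence $H_i$-invariant, and likewise for $j$. The compact group $H_i+H_j$ contains the closure of $N\Lambda$. By Lemma~\ref{lem:osc}, there is therefore one point $\omega$ at which both oscillations are at least $1$.

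Put $\epsilon=1/(2m)$. Choose a neighborhood $V$ of $\omega$ in which, outside a sparse set, $\varphi_{C,l}\le\varphi_{C,l}^+(\omega)+\epsilon$ for all $l\in J$. The group $\langle h_i,h_j\rangle$ has finite index in $\Lambda$, and its projection onto $\Z h_i$ along $h_j$ is Bohr continuous. So there is a neighborhood $V'$ of $\omega$ such that, for all $x,x'\in V'\cap\Lambda$, the progressions $x+\Z h_i$ and $x'+\Z h_j$ meet at a point of $V$.

For $l=i,j$, the set $X_l=\{x\in V'\cap\Lambda:\varphi_{C,l}(x)<\varphi_{C,l}^-(\omega)+\epsilon\}$ is not sparse. Thus for every large $R$ some ball of radius $R$ contains $\gg R^2$ of its points, and these lie on $\gg R$ progressions with step $h_l$. The two families of progressions cross at $\gg R^2$ points of $V$, all in a ball of radius $O(R)$. So some crossing point $x$ avoids both $Z$ and the sparse set above. By periodicity and Lemma~\ref{lem:key},
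\[
0\le F_C(x)\le\sum_{l\in J}\varphi_{C,l}^+(\omega)-2+m\epsilon\le-\tfrac12,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
By \eqref{eq:split} it suffices to treat $F_C$ on one coset $C'$ of $N\Lambda$. By Lemma~\ref{lem:one} there is $j\in J$ such that $\varphi_{C,i}^+=\varphi_{C,i}^-$ on the closure of $C'$ for all $i\ne j$. Then $g=\sum_{i\in J\setminus\{j\}}\varphi_{C,i}^+$ is continuous on this closure. By compactness, for each $\epsilon>0$ we have
\[
|F_C-\varphi_{C,j}-g|\le\epsilon\quad\text{on $C'$ outside a sparse set.}
\]
Put $h=Nh_j$. It follows that $\Delta_hg$ is within $2\epsilon$ of $\Z$ outside a sparse set. By continuity it is integer-valued, hence locally constant, and hence $Mh$-periodic for some $M\ge1$. Then $\Delta_{Mh}g$ is $Mh$-periodic as well, and it vanishes because $g$ is bounded. So $S=\{x\in C':\varphi_{C,j}(x)+g(x)>1/2\}$ is $Mh$-periodic, and $F_C=\1_S$ on $C'$ outside a sparse set.
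\end{proof}

\section{Structure of tilings by a measurable tile}\label{sec:structure}

We now remove the sparse error. From here on we freely replace the $h_j$ by positive integer multiples. Two elementary facts will be used. Let $Y$ be an $h_i$-periodic set with $\1_Y\in\M$, let $j\ne i$, and let $y\in\R^2$.
\begin{itemize}
\item[(F1)] If $h_j$ is parallel to $h_i$, then $y+nh_j\in Y$ for only finitely many $n$. Indeed, $Y$ meets the line in finitely many progressions of step $h_i$.
\item[(F2)] If $h_j$ is not parallel to $h_i$ and $Y$ is sparse, then $\{n:\dist(y+nh_j,Y)\le R\}$ has Banach density zero for each $R$. Indeed, $K$ such $n$ in an interval of length $L$ produce $\gg KL$ points of $Y$ in a ball of radius $O(L)$.
\end{itemize}

\subsection{Almost full cosets}

\begin{lemma}[Location of the negative values]\label{lem:full}
There is a $\delta$-separated set $P$, which is a finite disjoint union of adapted cosets $C$ with $|J_C|\ge2$, and there are integer-valued $h_j$-periodic $\psi_j\in\M$, such that
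\begin{equation}\label{eq:full}
\1_T=\1_P+\sum_j\psi_j .
\end{equation}
Moreover, if $P_j$ is the union of those cosets with $j\in J_C$, then $\psi_j\ge0$ outside $P_j$ and $\psi_j\1_{P_j}$ is sparse.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:dec}(i) to the sparse function in Proposition~\ref{prop:approx}. Its summands are sparse, and so integer-valued by Lemma~\ref{lem:dec}(ii). We obtain a decomposition $\1_T=\sum\varphi_j$ in which $\varphi_j$ is integer-valued and $Z_j=\{\varphi_j<0\}$ is sparse.

Let $q_i$ be as in Corollary~\ref{cor:q}. If $\dist(z,Z_i)>\diam\Omega$, then $q_i(z)\ge\varphi_i(z)\ge0$. By almost periodicity, $q_i\ge0$ everywhere. Choose $M\ge1$ with $\|\tau_{Mh_j}q_i-q_i\|_\infty<1$ for all $i,j$. Call a coset of one of the lattices $M\langle h_i,h_j\rangle$ \emph{almost full} if it is contained in $T$ up to a sparse set.

Let $y\in Z_j$ and $y_n=y+nh_j$. Let $I$ be the set of $i$ with $h_i$ not parallel to $h_j$. By (F1) and (F2), for $n$ outside a set of Banach density zero we have $\varphi_i(y_n)=0$ for $i\notin I\cup\{j\}$, and $0\le\varphi_i(y_n)\le q_i(y_n)$ for $i\in I$. For these $n$,
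\[
1\le\1_T(y_n)-\varphi_j(y)=\sum_{i\in I}\varphi_i(y_n)\le\sum_{i\in I}q_i(y_n)\le1 .
\]
So $q_i(y_n)=\varphi_i(y_n)$ for $i\in I$, one of these numbers is $1$, and the others are $0$. By almost periodicity, the last two assertions hold for the numbers $q_i(y_n)$ for \emph{every} $n$. Take $i\in I$ with $q_i(y)=1$. By the choice of $M$, $q_i(y_{Mn})=1$ for all $n$. Hence $\varphi_i=1$ on $y+M\langle h_i,h_j\rangle$ outside a sparse set. As all the sets $Z_l$ are sparse, this coset is almost full.

Let $P$ be the union of all almost full cosets. Suppose that $y\in C$ and $y'\in C'$ lie in such cosets and $0<|y-y'|<\delta$. For any $\epsilon>0$, the $\lambda\in\Lambda_C$ within $\epsilon$ of some $\lambda'\in\Lambda_{C'}$ form a Bohr neighborhood. For one of them both $y+\lambda$ and $y'+\lambda'$ lie in $T$, which is impossible for small $\epsilon$. So $P$ is $\delta$-separated. In particular there are finitely many almost full cosets, and two that meet have commensurable lattices. Passing to sublattices, we write $P$ as a finite disjoint union of cosets. Passing to multiples of the $h_j$, we make these cosets adapted. Then $|J_C|\ge2$ for each of them, and $Z_j\subset P_j$.

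Finally, the integer-valued function
\[
w=\sum_j\varphi_j\1_{P_j}-\1_P=-\1_{P\setminus T}-\sum_j\varphi_j\1_{P\setminus P_j}
\]
is supported on $P$ and annihilated by $\prod_j\Delta_{h_j}$. It is sparse by Lemma~\ref{lem:dec}(iii). By parts (i) and (ii) of that lemma, $w=\sum w_j$ with $w_j$ sparse, integer-valued, $h_j$-periodic and supported on $P_j$. Put $\psi_j=\varphi_j\1_{\R^2\setminus P_j}+w_j$.
\end{proof}

\begin{lemma}[No crossings]\label{lem:cross}
For every $k$, the function $\psi_k$ vanishes on $P\setminus P_k$.
\end{lemma}

\begin{proof}
Put $Y_j=\{\psi_j<0\}$, a sparse subset of $P_j$. Suppose that $\psi_k(y)\ge1$, where $y$ lies in a coset $C$ of $P$ with $k\notin J_C$.

Assume first that no $h_j$ with $j\in J_C$ is parallel to $h_k$. The integers $n$ with $0<\dist(nh_k,\Lambda_C)<\delta$ are relatively dense. By (F1) and (F2) we can choose one such that $z=y+nh_k$ lies in no $Y_j$, and is at distance more than $\delta$ from $Y_j$ whenever $h_j$ is not parallel to $h_k$. Take $z'\in C$ with $0<|z-z'|<\delta$. Then $z'$ also lies in no $Y_j$, since $C\cap P_j=\emptyset$ when $h_j$ is parallel to $h_k$. By \eqref{eq:full}, both $z$ and $z'$ belong to $T$. This is a contradiction.

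Now assume that $h_j$ is parallel to $h_k$ for some $j\in J_C$. Put $\ell=y+\R h_k$. A separated set cannot contain two progressions on $\ell$ with incommensurable steps. As $y+\Z h_j\subset P$, the set $P_k$ misses $\ell$. So $\psi_k\ge0$ on $\ell$, and the measure $\psi_k^0$ has a positive atom at the abscissa of $\ell$. This measure is almost periodic by Lemma~\ref{lem:ap}, because \eqref{eq:full} becomes a decomposition of $T$ when each coset of $P$ is added to a suitable $\psi_i$ with $i\ne k$.

Choose a net $z$, eventually in every Bohr neighborhood of $\R^2$, such that $\dist(z,\bigcup_iY_i)\to\infty$ and the limits $\Psi_i=\lim\tau_z\psi_i$ exist. Then $\Psi_i\ge0$, $\Psi_k^0=\psi_k^0$, and
\[
\lim\tau_z\1_T=\1_P+\sum_i\Psi_i .
\]
The support of this measure is $\delta$-separated. But it contains $y+\Z h_j$ and, since $\Psi_k$ has mass on $\ell$, also a progression on $\ell$ with step $h_k$. This is again a contradiction.
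\end{proof}

\subsection{}
We can now assemble the partition.

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
By \eqref{eq:full} and Lemma~\ref{lem:cross},
\[
\1_{T\setminus P}=\sum_j\psi_j\1_{\R^2\setminus P_j}.
\]
The $j$th summand is $h_j$-periodic, non-negative and integer-valued. So the summands are the indicators of a partition of $T\setminus P$.

For a coset $C$ of $P$ we have $-\1_{C\setminus T}=\sum_{j\in J_C}\psi_j\1_C$, with sparse summands. By Lemma~\ref{lem:dec}(ii), each summand takes values in $\{-1,0\}$. Thus $C\setminus T$ is the disjoint union of the $h_j$-periodic sets $Y_j\cap C$, $j\in J_C$, where $Y_j=\{\psi_j<0\}$. Choose $N$ with $N\Lambda_C\subset\langle h_i,h_j\rangle$ for all distinct $i,j\in J_C$. If two of these sets met the same coset $C'\subset C$ of $N\Lambda_C$, they would intersect. Hence $T\cap C'=C'\setminus Y_j$ for a single $j\in J_C$, and this set is $Nh_j$-periodic.

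We have partitioned $T$ into finitely many sets, each invariant under a positive integer multiple of one of the vectors of Proposition~\ref{prop:diff}. It remains to group them by that vector and take a common multiple.
\end{proof}

\section{From finite local complexity to a periodic tiling}\label{sec:periodic}

\begin{proof}[Proof of Theorem~\ref{thm:ptc}]
A periodic tiling has finite local complexity. Conversely, let $T$ be a tiling of finite local complexity. By Theorem~\ref{thm:weak}, write $T=T_1\sqcup\dots\sqcup T_m$ with $T_j$ non-empty and $h_j$-periodic, where the $h_j$ are pairwise incommensurable. Put $g_j=f*\1_{T_j}$. The corresponding function $q_j$ of Corollary~\ref{cor:q} is almost periodic and non-zero, so $T_j$ is relatively dense.

Suppose that $m\ge2$. For $i\ne j$, the set $T_j-T_i$ is locally finite and $\langle h_i,h_j\rangle$-invariant. So $\langle h_i,h_j\rangle$ is a lattice, and $T_j$ lies in finitely many of its cosets. For fixed $j$ these lattices are commensurable, since otherwise $T_j$ would lie on finitely many lines. Hence all the lattices $\langle h_i,h_j\rangle$ are commensurable, and their intersection $\Gamma$ is a lattice. For $b\in\Gamma$ and $i\neq j$, write $b\in n_ih_i+\Z h_j$. As $\sum_ig_i=1$,
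\[
\Delta_b^{m-1}g_j=\Bigl(\prod_{i\ne j}\Delta_{n_ih_i}\Bigr)g_j=0\quad\text{a.e.}
\]
Since $g_j$ is bounded, $\Delta_bg_j=0$ a.e. If $m=1$, put $\Gamma=\R^2$. In both cases $g_j$ is $\Gamma$-invariant and $T_j$ lies in finitely many cosets of $\Gamma$.

The rest is the usual pigeonhole argument. Fix $j$, take coordinates in which $h_j$ is vertical, and let $\Omega\subset B(0,R)$. By periodicity and finite local complexity, there are only finitely many sets $(T_j-t)\cap\{|x|\le R\}$ with $t\in T_j$. So two points $t,t'\in T_j$ give the same set, with $b=t'-t\in\Gamma$ having first coordinate $b_1>R$. Put
\[
\Sigma=t+\{0\le x<b_1\},\qquad S_j=(T_j\cap\Sigma)+\Z b .
\]
The sets $S_j$ and $T_j$ agree within distance $R$ of $\Sigma$. So $f*\1_{S_j}=g_j$ on $\Sigma$, and hence almost everywhere, because both sides are $b$-periodic.

It follows that $\sum_jf*\1_{S_j}=1$ a.e., so the $S_j$ are disjoint and their union is a tiling. Each $S_j$ is invariant under a lattice $\langle h_j,b\rangle$, which is commensurable with $\Gamma$ if $m\ge2$. The union is therefore periodic.
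\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
We check that the given tiling has finite local complexity; this observation goes back to Kenyon \cite{Ken}. Call two tiles adjacent if their boundaries share a segment. In an edge-to-edge tiling, adjacent tiles have a common vertex. In the other case, extend the shared segment to a maximal segment in the union of the boundaries. Each of its two sides is lined, from one endpoint to the other, by a bounded number of whole edges. In both cases, adjacent tiles differ by a sum of boundedly many differences of vertices of $\Omega$.

By following a generic segment, we see that two tiles at distance at most $R$ are joined by a chain of $O_R(1)$ adjacent tiles. So $T-T$ is locally finite, and Theorem~\ref{thm:ptc} applies.
\end{proof}

\end{document}
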